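\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theo}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fr}{\mathbb{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\PML}{\mathcal{PML}}

\begin{document}

\title{On diffeomorphisms of weakly reducible Heegaard splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Goeritz group of a Heegaard splitting, namely the intersection of the two handlebody groups in the mapping class group of the Heegaard surface, need not be finitely generated. This settles a problem which goes back to Minsky. Examples exist in every genus at least $4$, among the minimal genus splittings of hyperbolic homology spheres, and we compute their Goeritz groups. The proof resembles Moussard's proof of the Laudenbach--Po\'enaru theorem: a uniqueness result forces every diffeomorphism to respect a decomposition into compression bodies, and the diffeomorphisms are then obtained by interpolation in a product region. Finally, we apply this to spaces of Heegaard splittings.
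\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Goeritz provides finitely many generators for the group of symmetries of the genus--$2$ Heegaard splitting of $S^3$ \cite{Goeritz}. For any Heegaard splitting $M=V\cup_\Sigma W$ of a closed oriented $3$--manifold, the {\em Goeritz group} $\GG(V,W)$ is the group of mapping classes of $\Sigma$ which extend over both $V$ and $W$. Minsky asked when this group is finite and when it is finitely generated \cite[Section~5]{Gordon}.

Finite generation has been established in many cases. The group is finite for splittings of large distance, by Namazi \cite{Namazi}, and distance $4$ is enough, by Johnson \cite{Johnson}. It is finitely presented for reducible splittings of genus $2$, see Cho--Koda \cite{CK} and the references there. It is finitely generated for the genus--$3$ splittings of $S^3$, by Freedman and Scharlemann \cite{FS}, and of connected sums of two lens spaces, by Chen and Zou \cite{CZ}. Recently, Iguchi proved Powell's conjecture, which gives finite generation for all the splittings of $S^3$, and he obtained finite generation for strongly irreducible splittings of irreducible atoroidal manifolds (see \cite{Iguchi} and its introduction). To our knowledge, it has remained open whether every Goeritz group is finitely generated. We show that the answer is negative. Below, $P_n(F)$ is the pure braid group on $n$ strands of a surface $F$, and $\Fr_\infty$ is the free group of countably infinite rank.

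\begin{theo}[Theorem~\ref{th:examples}]
Let $g\geq4$ and let $F$ be a closed surface of genus $g-2$. There are infinitely many hyperbolic integral homology spheres of Heegaard genus $g$ which have a unique genus--$g$ splitting, with Goeritz group isomorphic to
\[\ker\big(P_4(F)\to P_2(F)\times P_2(F)\big),\]
where the map records the first two and the last two strands. This group surjects onto $\Fr_\infty$. In particular, it is not finitely generated.
\end{theo}

In every genus $g\geq5$, we also obtain splittings of hyperbolic manifolds whose Goeritz group is $\Fr_\infty\times\Fr_\infty$.

Our method resembles Moussard's proof of the Laudenbach--Po\'enaru theorem \cite{Moussard}. She first uses the uniqueness of a splitting to make an arbitrary diffeomorphism respect it. She then uses the fact that a diffeomorphism of a handlebody is determined by its restriction to the boundary, and fills in a product region with a level-preserving map $(p,t)\mapsto(f_t(p),t)$. Similar steps appear here one dimension lower. The splitting corresponds to the decomposition of $M$ into four compression bodies given by a weak reduction, and the product region is a neighborhood of the thin surface. The main new point is the uniqueness statement, which has to hold inside the fixed surface $\Sigma$, and not merely up to isotopy in $M$.

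The resulting criterion can be read on $\Sigma$. Let $a$ and $b$ be disjoint, non-isotopic, non-separating curves which bound disks in $V$ and $W$ respectively. We say that $(a,b)$ has {\em depth at least $3$} if $b$ is at distance at least $3$ from the meridians of the handlebody $V$ cut along the disk bounded by $a$, and symmetrically.

\begin{theo}[Theorem~\ref{th:main} and Proposition~\ref{prop:three}]
If a Heegaard splitting of genus $g\geq3$ has such a pair of depth at least $3$, then its Goeritz group is finitely generated if and only if $g=3$.
\end{theo}

Several of the objects we use have appeared before. Weak reductions are due to Casson and Gordon \cite{CG}, and they are known to produce infinite Goeritz groups, see \cite{Namazi,JR}. The elements which account for the failure of finite generation are eyeglass twists in the sense of \cite{FS}. Splittings with a single pair of disjoint disks were constructed by Q.~E \cite{E}, and Iguchi and Koda considered their Goeritz groups in \cite{IK}. Our proof of uniqueness borrows an idea from Leininger's proof of the Behrstock inequality, see \cite{Mangahas}.

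Some authors, following Johnson and McCullough \cite{JM}, reserve the name Goeritz group for the kernel of $\GG(V,W)\to\pi_0\Diff(M)$. This smaller group is known not to be finitely generated for the genus--$g$ splitting of $\sharp^g(S^1\times S^2)$, $g\geq2$, as a consequence of McCullough's work on twist groups \cite{McTwist}. In that case $\GG(V,W)$ itself is the handlebody group, which is finitely presented. In our hyperbolic examples, the two groups coincide. As a consequence, a component of the space of Heegaard splittings of a closed hyperbolic manifold can have infinite first Betti number (Corollary~\ref{cor:space}). We do not know whether finite generation of $\GG(V,W)$ can fail in genus $2$ or $3$.

\subsection*{Plan of the paper}
In Section~\ref{secWR}, we prove that a weak reduction of depth at least $3$ is unique. In Section~\ref{secG}, we construct diffeomorphisms by interpolation and we show that they form a subgroup of finite index in the Goeritz group. In Section~\ref{secEx}, we construct the examples, we deduce the result on spaces of splittings, and we discuss the case of genus $3$.

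\subsection*{Conventions}
Manifolds are oriented and diffeomorphisms preserve the orientation. A {\em curve} is an essential simple closed curve, and $T_c$ is the Dehn twist along the curve $c$. A {\em meridian} of a handlebody, or of a compression body, is a curve on its positive boundary which bounds an embedded disk. We denote by $\Mod(S;p_1,\dots,p_n)$ the mapping class group of a closed surface $S$ fixing each of the points $p_i$. We refer to \cite{FM} for the bigon criterion, the Birman exact sequence and other basic facts on these groups.

If $c$ is a union of disjoint curves on $S$, we denote by $S_c$ the closed surface obtained by cutting $S$ along $c$ and collapsing each boundary circle to a marked point. The complement of the marked points in $S_c$ is identified with $S\setminus c$.

\section{Uniqueness of weak reductions}
\label{secWR}

\subsection{Weak reductions and their depth}

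Let $H$ be a handlebody of genus at least $2$ and let $b$ be a curve on $\partial H$. We denote by $d(b,H)$ the distance from $b$ to the set of meridians of $H$ in the curve graph of $\partial H$. Thus $d(b,H)\geq3$ means that no curve is disjoint from both $b$ and a meridian.

If $a$ is a non-separating meridian of $H$, we denote by $H_a$ the handlebody obtained by cutting $H$ along a disk bounded by $a$. We identify its boundary with $(\partial H)_a$. The marked points are ignored when we speak of meridians of $H_a$ or of distances.

\begin{definition}
Let $M=V\cup_\Sigma W$ be a Heegaard splitting of genus $g\geq3$. In this paper, a {\em weak reduction} is a pair $(a,b)$ of disjoint, non-isotopic, non-separating curves on $\Sigma$, where $a$ is a meridian of $V$ and $b$ is a meridian of $W$. Its {\em thin surface} is $F=\Sigma_{a\cup b}$. Its {\em depth} is the minimum of $d(b,V_a)$ and $d(a,W_b)$.
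\end{definition}

Note that $b$ is essential in $\Sigma_a$. Indeed, a curve of $\Sigma\setminus a$ which bounds a disk in $\Sigma_a$ is parallel to $a$ if the disk contains one marked point, and separates $\Sigma$ if it contains both. Likewise, $a$ is essential in $\Sigma_b$.

We denote by $x,x'$ the marked points which come from $a$, and by $y,y'$ those which come from $b$. There are two cases.
\begin{itemize}
\item If $a\cup b$ does not separate $\Sigma$, then $F$ is connected, of genus $g-2$.
\item Otherwise, $F=F'\sqcup F''$, where $F'$ and $F''$ have positive genera whose sum is $g-1$. We choose the labels so that $x,y\in F'$ and $x',y'\in F''$.
\end{itemize}
In both cases, $F$ has a component of genus at least $2$ if and only if $g\geq4$.

\subsection{The uniqueness statement}

We need the following form of the usual outermost disk argument.

\begin{lemma} \label{lemma:wave}
Let $a$ and $c$ be non-isotopic non-separating meridians of a handlebody $H$, in minimal position. There is a component of $c\setminus a$ whose closure in $(\partial H)_a$ is a meridian of $H_a$.
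\end{lemma}
\begin{proof}
Choose transverse disks $D_a$ and $D_c$ bounded by $a$ and $c$, with no closed intersection curve. If $c$ is disjoint from $a$, then it bounds a disk in $H_a$, and it is essential in $(\partial H)_a$ by the observation above.

Assume that $c$ meets $a$ in $n>0$ points. An outermost arc of $D_a\cap D_c$ in $D_c$ cuts off a disk in $H_a$, which meets $c$ along an arc whose two ends are on the same side of $a$. In $(\partial H)_a$, this arc becomes a simple loop $w$ based at one of the marked points, say $x$, and $w$ bounds a disk in $H_a$. It remains to see that $w$ is essential.

Suppose $w$ bounds a disk $\Delta\subset(\partial H)_a$. Since $a$ and $c$ form no bigon, $\Delta$ contains the other marked point $x'$. The arcs of $c\setminus a$ issued from $x'$ stay in $\Delta$. None of them returns to $x'$, since this would again give a bigon. Hence there are $n$ such arcs, all ending at $x$. Together with the two ends of $w$, this gives at least $n+2$ ends of arcs at $x$, whereas there are exactly $n$.
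\end{proof}

\begin{proposition} \label{prop:unique}
Let $(a,b)$ be a weak reduction of depth at least $3$. If $c$ and $e$ are disjoint non-separating meridians of $V$ and $W$ respectively, then $c$ is isotopic to $a$ and $e$ is isotopic to $b$.
\end{proposition}
\begin{proof}
Put the four curves in pairwise minimal position. By symmetry, it is enough to obtain a contradiction when $c$ is not isotopic to $a$. In this case, Lemma~\ref{lemma:wave} provides a meridian $w\subset\Sigma_a$ of $V_a$, made of a component of $c\setminus a$ and at most one of the points $x,x'$. Since $d(b,V_a)\geq3$, the curves $w$ and $b$ intersect, and the complement of $w\cup b$ in $\Sigma_a$ is a union of open disks. In particular $c$ meets $b$, so that $e$ is not isotopic to $b$. Applying Lemma~\ref{lemma:wave} again, we get a meridian $w'\subset\Sigma_b$ of $W_b$, made of a component of $e\setminus b$ and at most one of the points $y,y'$.

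The image of $w$ in $F=(\Sigma_a)_b$ is a graph $\Gamma$, with vertices $y$ and $y'$, whose edges are the components of $w\setminus b$. Its complement is a union of open disks, so that $H_1(\Gamma;\Q)\to H_1(F;\Q)$ is onto. At most one edge of $\Gamma$ contains $x$ or $x'$. Let $\Gamma'$ be the graph obtained by removing this edge, if there is one. The image of $H_1(\Gamma';\Q)$ has codimension at most $1$ in $H_1(F;\Q)$, which has dimension at least $2$. Hence $\Gamma'$ contains an embedded cycle $\gamma$ which is non-zero in $H_1(F;\Q)$.

Since $\gamma$ avoids $x$ and $x'$, we can view it in $\Sigma_b$, where it is disjoint from $a$. It is essential there: a disk bounded by $\gamma$ could not contain the essential curve $a$, so that it would give a disk in $F$. Further, the edges of $\gamma$ are subarcs of $c$, which is disjoint from $e$. Hence $\gamma$ meets $w'$ in at most one point, namely the marked point on $w'$.

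If $\gamma$ can be isotoped off $w'$, set $m=w'$. Otherwise, $\gamma$ and $w'$ cross exactly once, and we let $m$ be the boundary of a regular neighborhood of $\gamma\cup w'$. This is a band sum of two copies of $w'$, and it is essential because $\Sigma_b$ has genus at least $2$. In both cases, $m$ is a meridian of $W_b$ and $\gamma$ can be made disjoint from $m$. Thus $d(a,W_b)\leq2$, a contradiction.
\end{proof}

\section{Goeritz groups via interpolation}
\label{secG}

Throughout this section, $M=V\cup_\Sigma W$ is a Heegaard splitting of genus $g\geq3$ with a weak reduction $(a,b)$ and thin surface $F$.

\subsection{A group of braids on the thin surface}

Forgetting either pair of marked points, we define
\[B(a,b)=\ker\big(\Mod(F;x,x',y,y')\to\Mod(F;x,x')\times\Mod(F;y,y')\big).\]
Note that this group does not depend on the handlebodies. Similarly, for a closed connected surface $S$ with two marked points $x$ and $y$, we set
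\[B(S)=\ker\big(\Mod(S;x,y)\to\Mod(S;x)\times\Mod(S;y)\big).\]

\begin{lemma} \label{lemma:free}
If $S$ is a torus, then $B(S)$ is free of rank $2$. If $S$ has genus at least $2$, then $B(S)\cong\Fr_\infty$.
\end{lemma}
\begin{proof}
By the Birman exact sequence, pushing the point $x$ identifies $\pi_1(S\setminus\{y\},x)$ with the kernel of $\Mod(S;x,y)\to\Mod(S;y)$. On this kernel, the map to $\Mod(S;x)$ is the composition
\[\pi_1(S\setminus\{y\},x)\to\pi_1(S,x)\to\Mod(S;x).\]
For a torus, the second arrow is trivial, and the result follows. In higher genus, it is injective. Then $B(S)$ is the kernel of the first arrow, that is the fundamental group of the universal cover of $S$ with the preimage of $y$ removed. This is a plane minus an infinite closed discrete set.
\end{proof}

\begin{proposition} \label{prop:B}
If $F=F'\sqcup F''$, then $B(a,b)=B(F')\times B(F'')$. If $F$ is connected of genus at least $2$, then $B(a,b)\cong\ker\big(P_4(F)\to P_2(F)\times P_2(F)\big)$. Whenever $g\geq4$, the group $B(a,b)$ surjects onto $\Fr_\infty$.
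\end{proposition}
\begin{proof}
The disconnected case follows from the definitions and Lemma~\ref{lemma:free}. Assume $F$ is connected of genus at least $2$. The elements of $B(a,b)$ are trivial in $\Mod(F)$, so that the Birman exact sequence gives the description in terms of braids.

Forgetting $x'$ and $y'$ defines a homomorphism $B(a,b)\to B(F)$. We show that it is onto. Let $\ell$ be a loop in $F\setminus\{x',y,y'\}$, based at $x$, which is conjugate to a small loop around $y$. Consider the mapping class obtained by pushing $x$ along $\ell$. It becomes trivial when $x$ is forgotten, hence it is trivial in $\Mod(F;y,y')$. It is also trivial in $\Mod(F;x,x')$, because $\ell$ is null-homotopic in $F\setminus\{x'\}$. Thus it belongs to $B(a,b)$. The images of these loops $\ell$ generate the kernel of $\pi_1(F\setminus\{y\},x)\to\pi_1(F,x)$, which is $B(F)$.
\end{proof}

\subsection{Interpolation}

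A mapping class of $\Sigma$ which preserves the isotopy class of $a$ induces a mapping class of $\Sigma_a$, and similarly for $b$. Let $\Stab(a,b)\subset\Mod(\Sigma)$ be the group of classes which preserve each of $a$ and $b$ up to isotopy. Ignoring the marked points, we get a homomorphism
\[\rho:\Stab(a,b)\to\Mod(\Sigma_a)\times\Mod(\Sigma_b).\]

We now place the thin surface in $M$. Let $h_a\subset V$ and $h_b\subset W$ be disjoint tubular neighborhoods of disks bounded by $a$ and $b$, so that $V=V_a\cup h_a$ and $W=W_b\cup h_b$. Set
\[M_1=V_a\cup h_b\qquad\text{and}\qquad M_2=W_b\cup h_a.\]
The common boundary of $M_1$ and $M_2$ is a copy of $F$. It contains a pair of disks $X=V_a\cap h_a$, centered at $x$ and $x'$, and a pair of disks $Y=W_b\cap h_b$, centered at $y$ and $y'$. Inserting a product, we write $M=M_1\cup\big(F\times[-1,1]\big)\cup M_2$, with
\begin{align*}
V&=V_a\cup\big((F\setminus\Int\,Y)\times[-1,0]\big)\cup\big(X\times[0,1]\big)\cup h_a,\\
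W&=h_b\cup\big(Y\times[-1,0]\big)\cup\big((F\setminus\Int\,X)\times[0,1]\big)\cup W_b.
\end{align*}
In this picture, $\Sigma$ is the union of $\big(F\setminus\Int(X\cup Y)\big)\times\{0\}$ and two annuli, with cores $a$ and $b$.

\begin{definition}
Let $(f_t)_{t\in[-1,1]}$ be a smooth path in $\Diff(F)$, equal to the identity for $t$ near $\pm1$, such that $f_t$ is the identity near $Y$ for $t\leq0$ and near $X$ for $t\geq0$. The associated {\em interpolation} is the diffeomorphism of $M$ given by $(p,t)\mapsto(f_t(p),t)$ on $F\times[-1,1]$ and by the identity elsewhere.
\end{definition}

Note that an interpolation preserves $V$ and $W$. Its restriction to $\Sigma$ is $f_0$, extended by the identity on the two annuli.

\begin{proposition} \label{prop:interpolation}
The kernel of $\rho$ is isomorphic to $B(a,b)$, and each of its elements is the restriction of an interpolation. In particular, $\ker\rho\subset\GG(V,W)$. If no component of $F$ is a torus, then every interpolation is isotopic to the identity of $M$.
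\end{proposition}
\begin{proof}
Let $\varphi\in\ker\rho$. A curve on a closed oriented surface is not isotopic to its reverse. Since $\varphi$ is trivial on $\Sigma_a$, it preserves the orientation of $b$, and thus its two sides. The same holds for $a$. Hence $\varphi$ induces a class $\kappa(\varphi)\in\Mod(F;x,x',y,y')$. The image of $\kappa(\varphi)$ in $\Mod(F;y,y')$ is induced by the image of $\varphi$ in $\Mod(\Sigma_a)$, so that it is trivial. By symmetry, we get a homomorphism $\kappa:\ker\rho\to B(a,b)$.

If $\kappa(\varphi)$ is trivial, then $\varphi=T_a^mT_b^n$ for some integers $m,n$. Now $\rho(\varphi)=(T_b^n,T_a^m)$, where $b$ is essential in $\Sigma_a$ and $a$ is essential in $\Sigma_b$. Thus $m=n=0$, and $\kappa$ is injective.

Take a class in $B(a,b)$, and represent it by a diffeomorphism $f$ which is the identity near $X\cup Y$. Since $f$ is trivial in $\Mod(F;x,x')$, it is isotopic, relative to $X$, to a product of twists along circles parallel to the components of $\partial X$. These twists are supported in disks disjoint from $Y$. Hence composing $f$ with them changes neither its class in $B(a,b)$ nor its isotopy class relative to $Y$. We make this correction, and the similar one at $Y$. Then $f$ is isotopic to the identity relative to $X$, and also relative to $Y$. These two isotopies form a path $(f_t)_{t\in[-1,1]}$ as in the definition, with $f_0=f$.

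Let $\varphi$ be the restriction to $\Sigma$ of the associated interpolation. The surface $\Sigma_a$ is the union of $F\setminus\Int\,Y$ and an annulus, and $(f_t)_{t\leq0}$ shows that $\varphi$ is trivial on it. Similarly, $\varphi$ is trivial on $\Sigma_b$. Hence $\varphi\in\ker\rho$, and $\kappa(\varphi)$ is the given class. This proves that $\kappa$ is an isomorphism, and that all the elements of $\ker\rho$ come from interpolations.

Finally, if all the components of $F$ have genus at least $2$, then the identity component of $\Diff(F)$ is contractible \cite{EE}. A null-homotopy of the loop $(f_t)$ is an isotopy from the interpolation to the identity.
\end{proof}

\subsection{The Goeritz group}

We need two rigidity properties of handlebodies. The first one is \cite[Lemma~2.4]{Moussard}.

\begin{lemma} \label{lemma:rigid}
Two diffeomorphisms of a handlebody which agree on the boundary are isotopic relative to the boundary.
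\end{lemma}

It implies that restriction to $\Sigma$ identifies $\GG(V,W)$ with the group of components of the group of diffeomorphisms of $M$ which preserve $V$ and $W$.

The second one is an instance of Johannson's finiteness theorem \cite{Johannson}; we recall how it follows from hyperbolization. For a curve $b$ on the boundary of a handlebody $H$, let $\Sym(H,b)\subset\Mod(\partial H)$ be the group of classes which extend over $H$ and preserve $b$ up to isotopy.

\begin{lemma} \label{lemma:finite}
If $H$ has genus at least $2$ and $d(b,H)\geq3$, then $\Sym(H,b)$ is finite.
\end{lemma}
\begin{proof}
No meridian is disjoint from $b$, so that $\partial H\setminus b$ is incompressible. Let $A\subset H$ be a properly embedded incompressible annulus disjoint from $b$. If $A$ were not boundary-parallel, a $\partial$--compression would give an essential disk disjoint from $A$. A component of $\partial A$ would then be disjoint from both $b$ and a meridian, which is excluded. Hence $A$ is parallel to an annulus in $\partial H$, which either misses $b$ or has $b$ as a core. It follows that $H$, together with an annular neighborhood of $b$, is an acylindrical pared manifold.

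By Thurston's hyperbolization theorem \cite{Morgan}, applied to the double, $H\setminus b$ has a complete hyperbolic metric of finite volume with totally geodesic boundary. By Mostow--Prasad rigidity, every diffeomorphism of $(H\setminus b,\partial H\setminus b)$ is homotopic, as a map of pairs, to one of its finitely many isometries. Thus $\Sym(H,b)$ has finite image in the mapping class group of $\partial H\setminus b$. The kernel consists of powers of $T_b$. A non-trivial power of a Dehn twist extends over $H$ only if the curve is a meridian \cite[Theorem~1]{McDehn}, so that this kernel is trivial.
\end{proof}

\begin{theorem} \label{th:main}
Let $M=V\cup_\Sigma W$ be a Heegaard splitting of genus $g\geq3$, with a weak reduction $(a,b)$ of depth at least $3$. There is an exact sequence
\[1\to B(a,b)\to\GG(V,W)\to\Sym(V_a,b)\times\Sym(W_b,a),\]
whose last term is finite. A diffeomorphism of $(M,V,W)$ whose class lies in $B(a,b)$ is isotopic to an interpolation, through diffeomorphisms of $(M,V,W)$. If $g\geq4$, then $\GG(V,W)$ is not finitely generated.
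\end{theorem}
\begin{proof}
Let $\varphi\in\GG(V,W)$. The curves $\varphi(a)$ and $\varphi(b)$ are disjoint non-separating meridians of $V$ and $W$. By Proposition~\ref{prop:unique}, we have $\varphi\in\Stab(a,b)$, and we can choose a representative which preserves $a$ and $b$. Two disks in $V$ with the same boundary are isotopic. Hence an extension of $\varphi$ over $V$ can be chosen to preserve $h_a$, and it restricts to a diffeomorphism of $V_a$. This shows that the first component of $\rho(\varphi)$ lies in $\Sym(V_a,b)$. Likewise, the second one lies in $\Sym(W_b,a)$. These groups are finite by Lemma~\ref{lemma:finite}.

The exact sequence is now given by Proposition~\ref{prop:interpolation}. The assertion on diffeomorphisms follows from the same proposition and Lemma~\ref{lemma:rigid}. If $g\geq4$, then $B(a,b)$ is not finitely generated, by Proposition~\ref{prop:B}. Since it has finite index in $\GG(V,W)$, the latter is not finitely generated either.
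\end{proof}

\section{Examples and spaces of Heegaard splittings}
\label{secEx}

\subsection{Hyperbolic examples}

We obtain weak reductions of large depth by Hempel's method \cite{Hempel}. To remove the finite groups in Theorem~\ref{th:main}, we use a result of Masur. Given a handlebody $H$, let $\OO(H)\subset\PML(\partial H)$ be the set of projective measured laminations which have non-zero intersection number with every element of the closure of the set of meridians.

\begin{theorem}[Masur \cite{Masur}] \label{th:Masur}
If $H$ has genus at least $2$, then $\OO(H)$ is open and non-empty, and the handlebody group of $H$ acts on it properly discontinuously.
\end{theorem}

\begin{lemma} \label{lemma:far}
Let $H$ be a handlebody of genus at least $2$, let $b$ be a curve on $\partial H$, and let $N$ be an integer. There is a product $q$ of twists along separating curves such that $d(q(b),H)\geq N$. If $H$ has genus at least $3$, we can further require that $\Sym(H,q(b))$ be trivial.
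\end{lemma}
\begin{proof}
Recall that the action of $\Mod(\partial H)$ on $\PML(\partial H)$ is minimal, and that the iterates of any curve under a pseudo-Anosov class converge to its attracting lamination, which is filling and uniquely ergodic \cite{FLP}.

We first choose a non-empty open set $U\subset\OO(H)$. In genus $2$, take $U=\OO(H)$. Assume the genus is at least $3$. We claim that the fixed set of a non-trivial class $h$ has empty interior in $\PML(\partial H)$. Otherwise, this interior contains the attracting lamination of a pseudo-Anosov class $r$. Take finitely many curves whose twists generate $\Mod(\partial H)$. For large $n$, the class $r^{-n}hr^n$ fixes each of them, so that it is central. Since the center is trivial, this proves the claim. By Baire's theorem, some point of $\OO(H)$ has a trivial stabilizer. By Theorem~\ref{th:Masur}, it has a neighborhood $U\subset\OO(H)$ which is disjoint from all its other translates under the handlebody group. Then $\Sym(H,c)$ is trivial for every curve $c\in U$.

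The group generated by the separating twists is normal and contains pseudo-Anosov classes \cite{Thurston}. By minimality, it contains one, say $p$, whose attracting lamination $\lambda$ lies in $U$. For large $n$, we have $p^n(b)\in U$. It remains to see that $d(p^n(b),H)$ tends to infinity. If not, along a subsequence, there are paths $p^n(b)=c_0^n,\dots,c_k^n$ in the curve graph, with $k$ fixed and $c_k^n$ a meridian, such that each sequence $(c_i^n)_n$ has a limit $\lambda_i$ in $\PML(\partial H)$. Consecutive limits have zero intersection number. Since $\lambda_0=\lambda$ is filling and uniquely ergodic, they are all equal to $\lambda$. Hence $\lambda$ is a limit of meridians, which contradicts $\lambda\in\OO(H)$. We take $q=p^n$ with $n$ large.
\end{proof}

\begin{lemma} \label{lemma:modify}
Let $M^0=V^0\cup_\Sigma W^0$ be a Heegaard splitting of genus $g\geq3$ with a weak reduction $(a,b)$, and let $N$ be an integer. There is a splitting $M=V\cup_\Sigma W$, with $H_*(M)\cong H_*(M^0)$, for which $(a,b)$ is a weak reduction of depth at least $N$. If $g\geq4$, we can further require that $\GG(V,W)=B(a,b)$.
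\end{lemma}
\begin{proof}
We may assume $N\geq3$. Let $q\in\Mod(\Sigma_a)$ be given by Lemma~\ref{lemma:far} for $(V^0_a,b)$. Isotope the separating curves which define $q$ off a disk containing $x$ and $x'$. They become separating curves of $\Sigma$ disjoint from $a$. The corresponding product of twists $\tilde q\in\Mod(\Sigma)$ fixes $a$, induces $q$, and acts trivially on $H_1(\Sigma)$. Let $V$ be the handlebody whose meridians are the images under $\tilde q^{-1}$ of those of $V^0$. Then $a$ is a meridian of $V$, and the pair $(V_a,b)$ is diffeomorphic to $(V^0_a,q(b))$. Define $W$ in the same way.

The subgroups of $H_1(\Sigma)$ spanned by the meridians of the two handlebodies have not changed, so that the homology of the manifold is the same. The last assertion follows from Theorem~\ref{th:main}.
\end{proof}

To control the manifold, we use the following results, where the {\em distance} of a splitting is the distance between the two sets of meridians in the curve graph. The first one is due to Haken and Casson--Gordon \cite{CG} for spheres and disks; for annuli and tori, see Hempel \cite{Hempel} and Scharlemann \cite{Scharlemann}.

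\begin{theorem} \label{th:simple}
A compact $3$--manifold with a Heegaard splitting of distance at least $3$ contains no essential sphere, disk, annulus or torus.
\end{theorem}

\begin{theorem}[Kobayashi--Qiu \cite{KQ}] \label{th:KQ}
Let $F$ be a closed connected essential surface which cuts a compact $3$--manifold $M$ into two manifolds $M_1$ and $M_2$, of Heegaard genera $g_1$ and $g_2$. Assume each $M_i$ has a Heegaard splitting of distance greater than $2\big(g_1+g_2-g(F)\big)$. Then the amalgamation of these splittings is the unique minimal genus Heegaard splitting of $M$, up to isotopy.
\end{theorem}

\begin{lemma} \label{lemma:hyperbolic}
Let $M=V\cup_\Sigma W$ be a genus--$g$ splitting with a weak reduction of depth at least $2g+2$, whose thin surface $F$ has no torus component. Then $M$ is hyperbolic. If $F$ is connected, then $\Sigma$ is the unique minimal genus Heegaard surface of $M$, up to isotopy.
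\end{lemma}
\begin{proof}
The manifold $M_1=V_a\cup h_b$ has a Heegaard splitting of genus $g-1$, into a copy of $V_a$ and the compression body $C=(\Sigma_a\times I)\cup h_b$. Every meridian of $C$ can be isotoped off $b$. Otherwise, the outermost disk argument of Lemma~\ref{lemma:wave} would give an essential curve on $F$ which bounds a disk in $F\times I$. Hence this splitting has distance at least $d(b,V_a)-1\geq2g+1$. The same holds for $M_2$, and $V\cup_\Sigma W$ is the amalgamation of the two splittings along $F$.

By Theorem~\ref{th:simple}, the surface $F$ is incompressible and $M$ is irreducible. An incompressible torus in $M$ could be isotoped either to meet the $M_i$ along essential annuli, or to lie in some $M_i$, where it cannot be boundary-parallel. Both cases are excluded. Further, $M$ is not Seifert fibered, since $F$ would then be horizontal and the $M_i$ would be $I$--bundles, which contain essential annuli. Hence the Haken manifold $M$ is hyperbolic \cite{Morgan}. When $F$ is connected, we have $g_1+g_2-g(F)\leq g$, and Theorem~\ref{th:KQ} applies.
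\end{proof}

\begin{theorem} \label{th:examples}
Let $g\geq4$.
\begin{enumerate}
\item Let $M^0$ be a closed $3$--manifold of Heegaard genus at most $g-2$, for instance $S^3$. There are infinitely many closed hyperbolic $3$--manifolds of Heegaard genus $g$, with the integral homology of $M^0$, whose genus--$g$ Heegaard surface is unique up to isotopy and has Goeritz group isomorphic to $\ker\big(P_4(F)\to P_2(F)\times P_2(F)\big)$, where $F$ has genus $g-2$. This group surjects onto $\Fr_\infty$.
\item If $g\geq5$, there is a closed hyperbolic $3$--manifold with a genus--$g$ splitting whose Goeritz group is isomorphic to $\Fr_\infty\times\Fr_\infty$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (1), take a genus--$g$ splitting of $M^0$ which is stabilized at least twice. Choose a non-separating meridian $a$ of the first handlebody in one stabilization, and a non-separating meridian $b$ of the second handlebody in another. This is a weak reduction with a connected thin surface. Apply Lemma~\ref{lemma:modify} with $N\geq2g+2$. By Lemma~\ref{lemma:hyperbolic} and Proposition~\ref{prop:B}, the resulting manifold has all the required properties. Its minimal genus Heegaard surface is unique, and so is the weak reduction, by Proposition~\ref{prop:unique}. Hence the depth is an invariant of the manifold, and letting $N$ grow gives infinitely many manifolds.

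For (2), choose disjoint non-separating curves $a$ and $b$ on $\Sigma$ whose union cuts $\Sigma$ into pieces of genera $2$ and $g-3$. Choose any handlebodies $V^0$ and $W^0$ in which $a$ and $b$ respectively are meridians, and conclude in the same way.
\end{proof}

\subsection{Spaces of Heegaard splittings}

Let $\mathcal H(M,\Sigma)$ be the space of cooriented surfaces in $M$ which are isotopic to $\Sigma$. Johnson and McCullough \cite[Theorem~1]{JM} proved that, in genus at least $2$, the map $\pi_i\Diff(M)\to\pi_i\mathcal H(M,\Sigma)$ is an isomorphism for $i\geq2$, and that there is an exact sequence
\[1\to\pi_1\Diff(M)\to\pi_1\mathcal H(M,\Sigma)\to\GG(V,W)\to\pi_0\Diff(M).\]
They work without coorientations; our space covers a component of theirs with degree at most $2$.

\begin{corollary} \label{cor:space}
For the splittings constructed in Theorem~\ref{th:examples}, the space $\mathcal H(M,\Sigma)$ is aspherical, with fundamental group $\GG(V,W)$. In particular, its first Betti number is infinite. In case (2), it has the weak homotopy type of a product of two infinite wedges of circles.
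\end{corollary}
\begin{proof}
Since $M$ is hyperbolic, the components of $\Diff(M)$ are contractible \cite{Gabai}. Further, we have $\GG(V,W)=B(a,b)$, so that the last map in the sequence is trivial by Proposition~\ref{prop:interpolation}.
\end{proof}

\subsection{The case of genus three}

In genus $3$, weak reductions of depth at least $3$ exist by Lemma~\ref{lemma:modify}, but the thin surface is a union of tori. We check that they never give a counterexample to finite generation.

\begin{proposition} \label{prop:three}
The Goeritz group of a genus--$3$ Heegaard splitting with a weak reduction of depth at least $3$ is finitely generated.
\end{proposition}
\begin{proof}
By Theorem~\ref{th:main}, it is enough to consider $B(a,b)$. If $F$ is disconnected, this is a product of two free groups of rank $2$, by Lemma~\ref{lemma:free}. Assume $F$ is a single torus, which we view as an elliptic curve with origin $x=0$.

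The kernel of $\Mod(F;x,x',y,y')\to\Mod(F;x)$ is the fundamental group of the space $\CC$ of triples $(x',y,y')$ of distinct points in $F\setminus\{0\}$. Set $u=x'$ and $v=y'-y$. Using translations to fix $y$, we see that $B(a,b)$ is the kernel of the homomorphism induced by $(u,v):\CC\to(F\setminus\{0\})^2$. Let $\Omega$ be the universal cover of $(F\setminus\{0\})^2$. Then $B(a,b)$ is the fundamental group of
\[\widetilde\CC=\big\{(\omega,y)\in\Omega\times F\ \big|\ y\notin\{0,\,u,\,-v,\,u-v\}\big\},\]
where $(u,v)$ is the image of $\omega$.

Let $\Omega'\subset\Omega$ be the complement of the complex curves $u=\pm v$, and let $\widetilde\CC'$ be its preimage in $\widetilde\CC$. Over $\Omega'$, the four excluded points are distinct, so that $\widetilde\CC'\to\Omega'$ is a bundle whose fiber is a torus with four punctures. By general position, $\pi_1(\widetilde\CC')\to\pi_1(\widetilde\CC)$ is onto; let $R$ be its kernel. Since $\Omega$ is simply connected, $\pi_1(\Omega')$ is normally generated by the boundaries of small disks transverse to the removed curves. Each such disk lifts to $\widetilde\CC$, with $y$ constant. Hence $R$ surjects onto $\pi_1(\Omega')$. It follows that the fundamental group of the fiber surjects onto $\pi_1(\widetilde\CC)$, so that $B(a,b)$ is generated by five elements.
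\end{proof}

\end{document}
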